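\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}
\newcommand{\db}{\,\bar d}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ft}{f_{\mathrm{tree}}}

\begin{document}

\title{The distribution of the geodesic tree in last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the tree of geodesics from one point in Brownian last-passage percolation and in its scaling limit, the directed landscape. The joint density of any number of non-coalescing branches is shown to be an antisymmetrized contour integral of a Fredholm determinant. This gives all finite-dimensional distributions of the tree, including the joint law of its branching times.
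\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

The subject of this paper is the geodesic tree in directed last-passage percolation, that is, the union of the optimal paths that start from a given point. Followed backwards in time, these paths form a system of coalescing curves, the counterpart in the KPZ universality class of coalescing Brownian motions. The Brownian system is solved by the Karlin--McGregor determinant, \cite{KaMc}, \cite{Warr}. Geodesics, on the other hand, are not independent before they meet, and each of them depends on the environment at all times. We will show that they nevertheless obey a formula of Karlin--McGregor type. To turn it into a formula that has a scaling limit, we use the method by which Johansson computed the two-time distribution of the last-passage times, \cite{JoTwo}.

Let $B_1,B_2,\dots$ be independent standard Brownian motions. For $s\le t$ and $k\le l$ the last-passage time is
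\begin{equation}\label{Gdef}
G(s,k;t,l)=\max_{s=s_{k-1}\le s_k\le\dots\le s_l=t}\ \sum_{j=k}^l\big(B_j(s_j)-B_j(s_{j-1})\big),
\end{equation}
and we put $G(t,n)=G(0,1;t,n)$. A maximizer is called a geodesic. We view it as a path which is on line $j$ during $[s_{j-1},s_j]$. Dauvergne, Ortmann and Vir\'ag proved in \cite{DOV} that, under KPZ scaling, (\ref{Gdef}) converges to the directed landscape $\cL(x,\tau;x',\tau')$, and that the geodesics converge to those of $\cL$. The geometric, exponential and Poisson models have the same limit, \cite{DaVi}. For fixed $x\in\mathbb{R}$ and $\tau>0$ there is almost surely a unique geodesic
\[
\Pi_{x,\tau}:[0,\tau]\to\mathbb{R}
\]
in $\cL$ from $(0,0)$ to $(x,\tau)$. By uniqueness, two such geodesics that meet at some time agree at all earlier times, so they form a tree. The problem is to find the joint law of finitely many of them. For instance, what is the probability that $m$ geodesics are all distinct at a given time, and what is the joint law of the times at which they branch?

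Much is known about the geometry of geodesic trees, see for example \cite{BSS}, \cite{BuFe} and \cite{RaVi}, but the exact results concern one or two geodesics. Liu found the joint density of the position of one geodesic at one time and the passage times before and after that point, \cite{LiuGeo}, see also \cite{LMT}. Pimentel related the coalescence time of two semi-infinite geodesics to an exit point by duality, \cite{Pim}. Very recently Gu, Quastel and Xian, \cite{GQX}, and R. Zhang, \cite{Zha}, found identities between coalescence probabilities for two geodesics and covariances of the height function, for flat and Brownian boundary data. We know of no formula in the literature that involves three or more geodesics. The multi-time formulas of \cite{JoTwo}, \cite{JoRa} and \cite{LiuMulti} give the joint law of the passage times from the origin, but they do not record which path is optimal.

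Our main result, Theorem \ref{ThMain}, is a formula for the joint density of an arbitrary number of distinct branches of the tree, observed at an arbitrary number of times, together with the passage times to the observed points. Theorem \ref{ThAll} removes the condition that the branches are distinct. The formula for the model (\ref{Gdef}) before the limit is (\ref{finite}).

The method of \cite{JoTwo} starts from a determinantal transition function. Summation by parts makes the two determinants that meet at an intermediate time antisymmetric in the particles. A condition on one particle then becomes a condition on a particle count, which can be imposed by a contour integral and is compatible with the Cauchy--Binet identity. We add two things. The first is a transition density that also records where $m$ geodesics come from, Proposition \ref{PropTransition}. It extends Warren's formula, \cite{Warr}. It contains one auxiliary variable per geodesic, as in the nested Bethe ansatz, \cite{Yang}, and its proof uses competition interfaces, \cite{FePi}. For related transition probabilities in exclusion processes with second class particles, see \cite{ChSc} and \cite{TrWi}. The second is a form of Johansson's summation by parts for a group of particles confined between two fixed ones, Lemma \ref{LemParts}. It is needed because several geodesics are observed at the same time.

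The paper is organized as follows. Section \ref{secresults} contains the formula and the two theorems. In section \ref{secproofmain} we reduce the main theorem to a number of lemmas, whose proofs occupy sections \ref{secprooflemmas} and \ref{secasymptotics}. Branches that coalesce are treated in section \ref{secmore}, and section \ref{secold} has some comments on earlier formulas.

\bigskip
\noindent
{\bf Notation} We write $1(\cdot)$ for an indicator, $\gamma_\rho$ for the circle $|z|=\rho$ oriented counterclockwise, and $\Gamma_c$ for the line $\operatorname{Re}z=c$ oriented upwards. In contour integrals $\db z=dz/2\pi\mathrm{i}$. The principal part at the origin of a meromorphic function $f$ is $[f]_-$, and $\cP_k$ is the span of $w^{-1},\dots,w^{-k}$.

\section{Results}\label{secresults}

Fix times $0=\tau_0<\tau_1<\dots<\tau_p$. The part of the tree that we observe is described by a \emph{diagram}. It consists of nodes $1,\dots,q$, a non-decreasing surjection $\ell:\{1,\dots,q\}\to\{1,\dots,p\}$ giving the \emph{level} of each node, and two sets of nodes $\cA$ and $\cB$, which may intersect. We require that the set
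\[
\cM=\{\text{bijections }\pi:\cA\to\cB\,;\ \ell(\pi(r))=\ell(r)+1\text{ for all }r\in\cA\}
\]
is non-empty. Let $\pi_0$ be the increasing element of $\cM$, and let $\sgn\pi$ be the sign of $\pi_0^{-1}\pi$. Put $\nu=|\cA|$ and $\chi_r=1(r\in\cA)$. We add a root node $0$ with $\ell(0)=0$ and $x_0=0$.

Think of each $r\in\cA$ as joined by an edge to $\pi_0(r)$. The nodes $r\ge1$ outside $\cA$ are called \emph{tips}. Following the edges upwards from a node $r\ge1$, we arrive at a tip $r^*$. Give each tip $r$ a fixed position $x_r\in\mathbb{R}$, and define for $1\le r\le q$
\begin{equation}\label{XH}
\mathsf{X}_r=\Pi_{x_{r^*},\tau_{\ell(r^*)}}(\tau_{\ell(r)}),\qquad \mathsf{H}_r=\cL(0,0;\mathsf{X}_r,\tau_{\ell(r)}).
\end{equation}
Let $\cO$ be the open set of all $((x_r)_{r\in\cA},(h_r)_{1\le r\le q})\in\mathbb{R}^{\nu+q}$ such that $x_r<x_s$ whenever $r<s$ are nodes on the same level.

We now define the density on $\cO$. Put $\cE_0=1$ and
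\begin{equation}\label{Elimit}
\cE_r(z)=\exp\big(\tfrac13\tau_{\ell(r)}z^3-x_rz^2-h_rz\big).
\end{equation}
Let $\pi\in\cM$, and let $u_1,\dots,u_q$ and $\lambda_r$, $r\in\cA$, be complex parameters. For $r\ge1$ define the polynomials
\begin{equation}\label{UV}
U_r(w)=\prod_{\substack{s\le r\\ \ell(s)=\ell(r)}}u_s(\lambda_s-w)^{\chi_s},\qquad
V_r(z)=\prod_{\substack{s\in\cA,\ \pi(s)\le r\\ \ell(\pi(s))=\ell(r)}}(\lambda_s-z).
\end{equation}
Let $U_r^-$ and $V_r^-$ be the same products with $\le r$ replaced by $<r$, and set
\begin{equation}\label{Wdef}
W_r(z,w)=\frac{U_r(w)}{V_r(z)},\qquad W_r^-(z,w)=\frac{U^-_r(w)}{V^-_r(z)},\qquad \Delta_r=W_r-W_r^-.
\end{equation}
For the root we set $W_0=\Delta_0=1$. Choose $d\ge q+1$ so that
\begin{equation}\label{dcondition}
(d-q)(\tau_{\ell(s)}-\tau_{\ell(r)})>|x_s-x_r|\quad\text{whenever }\ell(r)<\ell(s).
\end{equation}
For $r\ge1$, let $\Sigma_r$ consist of a left contour $\Gamma_{-d-r}$ and a right contour $\Gamma_{d-r}$. Let $\Sigma_0$ consist of the left contour $\Gamma_{-d}$ only. For $w\in\Sigma_s$ put
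\begin{equation}\label{Jdef}
J_{s,r}(w)=\frac{\cE_s(w)}{\cE_r(w)}\times
\begin{cases}1(\ell(r)<\ell(s))&\text{on the right contour,}\\ 1(r>s)/W_s(w,w)&\text{on the left contour.}\end{cases}
\end{equation}
Let $\Sigma$ be the disjoint union of $\Sigma_0,\dots,\Sigma_q$ with the measure $\db z$, and let $\mathcal{I}=\{(r,j)\,;\,1\le r\le q,\ 0\le j\le\chi_r\}$ with counting measure. Define kernels on $\Sigma\times\Sigma$, $\Sigma\times\mathcal{I}$ and $\mathcal{I}\times\Sigma$ by
\begin{equation}\label{kernels}
\begin{gathered}
K(s,w;r,z)=J_{s,r}(w)\frac{\Delta_r(z,w)}{z-w},\\
S(s,w;r,j)=J_{s,r}(w)U_r^-(w)w^j,\qquad \Lambda(s,j;r,z)=\delta_{rs}\frac{z^j}{V_r(z)},
\end{gathered}
\end{equation}
where $K=0$ if $r=s$. Consider the Fredholm determinant
\begin{equation}\label{Ddef}
\cD_\pi(\lambda,u)=\det\begin{pmatrix}I-K&-S\\ \Lambda&0\end{pmatrix}_{L^2(\Sigma)\oplus\mathbb{C}^{\mathcal{I}}}.
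\end{equation}
After conjugation by $e^{|w|}$ this operator is the identity plus a trace-class operator, see Lemma \ref{LemTrace}. Finally, define
\begin{equation}\label{ftree}
\ft=(-1)^q2^\nu\sum_{\pi\in\cM}\sgn\pi\int_{\Gamma_0^\nu}\db\lambda\int_{\gamma_1^q}\db u\ \cD_\pi(\lambda,u)\prod_{r=1}^qu_r^{\chi_r-1}.
\end{equation}
The $u$-integrals are performed first. We will see that the $\lambda$-integrals then converge absolutely, and that $\ft$ is continuous on $\cO$ and independent of $d$.

\begin{theorem}\label{ThMain}
For every diagram and every choice of positions for the tips, the restriction to $\cO$ of the law of $((\mathsf{X}_r)_{r\in\cA},(\mathsf{H}_r)_{1\le r\le q})$ has the density $\ft$.
\end{theorem}

As an example, take $p=2$, let $\cA=\{1,\dots,m\}$ be the first level and $\cB=\{m+1,\dots,2m\}$ the second, and put the tips at $y_1<\dots<y_m$. We get the probability that $m$ geodesics do not meet during $[\tau_1,\tau_2]$,
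\begin{equation}\label{noncoal}
\mathbb{P}\big[\Pi_{y_1,\tau_2}(\tau_1)<\dots<\Pi_{y_m,\tau_2}(\tau_1)\big]=\int_{\cO}\ft.
\end{equation}

Since geodesics coalesce, their joint law also has singular parts. These are given by the same densities.

\begin{theorem}\label{ThAll}
Let $(y_i,\tau_{\ell_i})$, $1\le i\le m$, be distinct points with $1\le\ell_i\le p$ and $\max\ell_i=p$. Let $F$ be a bounded measurable function of the positions $\Pi_{y_i,\tau_{\ell_i}}(\tau_k)$, $1\le k\le\ell_i$, and of the passage times from the origin to these points. Then $\mathbb{E}F$ is a finite sum of terms
\[
\pm\int_{\cO}F\,\ft .
\]
In each term the diagram has the given points as its tips, and each argument of $F$ is set equal to one of the $x_r$ or $h_r$. The list of terms does not depend on $F$, and it is generated by the recursion (\ref{recursionF}).
\end{theorem}

Theorem \ref{ThMain} is proved in section \ref{secproofmain} and Theorem \ref{ThAll} in section \ref{secmore}.

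\section{Proof of the Main theorem}\label{secproofmain}

Here we go through the steps of the proof. The proposition and the lemmas are proved in the two sections that follow.

Let $\mathbb{W}_N=\{\mathbf{x}\in\mathbb{R}^N\,;\,x_1\le\dots\le x_N\}$. For $\mathbf{x}\in\mathbb{W}_N$ define $\mathbf{X}(t)\in\mathbb{W}_N$ by
\begin{equation}\label{Xdef}
X_l(t)=\max_{k\le l}\big(x_k+G(0,k;t,l)\big),\qquad1\le l\le N.
\end{equation}
Fix $t>0$. By Fubini's theorem, for almost every $\mathbf{x}$ each of these maxima is almost surely attained at a single $k$, which we denote by $\Phi_t(l)$. We write $\cC$ for any contour of the form
\[
\cC=\Gamma_c-\gamma_\rho,\qquad 0<\rho<1<c.
\]
Our integrands have poles at the origin and on $\gamma_1$, and Gaussian decay in vertical strips. If there are no poles on $\gamma_1$, then $\cC$ can be replaced by any vertical line to the left of the origin.

\begin{proposition}\label{PropTransition}
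Let $m\ge0$ and $1\le k_1<\dots<k_m\le l_1<\dots<l_m\le N$. For almost every $\mathbf{x}\in\mathbb{W}_N$, and for every $\mathbf{x}$ if $m=0$, the measure $\mathbb{P}[\mathbf{X}(t)\in d\mathbf{y},\ \Phi_t(l_a)=k_a,\ 1\le a\le m]$ on $\mathbb{W}_N$ has the density
\begin{equation}\label{Trans}
\sum_{\pi\in S_m}\sgn\pi\int_{\gamma_1^m}\db\lambda\,\prod_{a=1}^m\lambda_a^{k_a-l_{\pi(a)}-1}\det\big(Q_{ij}(y_j-x_i)\big)_{1\le i,j\le N},
\end{equation}
where
\begin{equation}\label{Qij}
Q_{ij}(y)=\int_{\cC}z^{j-i}e^{tz^2/2-yz}\prod_{a=1}^m(-z)^{1(i=k_a)}(\lambda_a-z)^{1(i>k_a)-1(j\ge l_{\pi(a)})}\db z.
\end{equation}
\end{proposition}

The case $m=0$ is Warren's formula, \cite{Warr}.

Fix a diagram and times $0=t_0<t_1<\dots<t_p$. The process $\mathbf{G}(t)=(G(t,1),\dots,G(t,N))$ is (\ref{Xdef}) with $\mathbf{x}=0$, and it has a density for $t>0$. Hence, for $2\le k\le p$, there is almost surely a unique $j=\Phi^{(k)}(l)$ that maximizes $G(t_{k-1},j)+G(t_{k-1},j;t_k,l)$. Every geodesic from $(0,1)$ through $(t_k,l)$ is on this line at time $t_{k-1}$.

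Take integers $1\le n_1<\dots<n_q=N$ and real numbers $a_1,\dots,a_q$ that increase within each level. Let $P(\mathbf{n},\mathbf{a})$ be the density defined by
\begin{equation}\label{Pdef}
P(\mathbf{n},\mathbf{a})\,d\mathbf{a}=\mathbb{P}\big[G(t_{\ell(r)},n_r)\in da_r,\ 1\le r\le q;\ \ \Phi^{(\ell(r)+1)}(n_{\pi_0(r)})=n_r,\ r\in\cA\big].
\end{equation}
By the Markov property, $P$ is the integral of a product of $p$ densities (\ref{Trans}), in which the coordinate $n_r$ at time $t_{\ell(r)}$ is fixed at $a_r$. The Cauchy--Binet identity does not apply as it stands, since each particle carries its own power of $z$. Following \cite{JoTwo}, we deal with this by integration by parts.

It is convenient to use anticommuting variables $\theta_i,\bar\theta_i$, $1\le i\le N$. For an $N\times N$ matrix $M$ put $\langle M\rangle=\sum M_{ij}\theta_i\bar\theta_j$. These elements commute with each other. If $\Theta=\theta_1\bar\theta_1\cdots\theta_N\bar\theta_N$ and $\alpha_j,\beta_j$ are column vectors, then
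\begin{equation}\label{grassmann}
\frac{\langle M\rangle^N}{N!}=\det(M)\,\Theta,\qquad
\prod_{j=1}^N\langle\alpha_j\beta_j^{\mathsf T}\rangle=\det(\alpha_1,\dots,\alpha_N)\det(\beta_1,\dots,\beta_N)\,\Theta.
\end{equation}
Moreover, $\langle\alpha_1\beta_1^{\mathsf T}\rangle\langle\alpha_2\beta_2^{\mathsf T}\rangle=0$ if $\alpha_1=\alpha_2$ or $\beta_1=\beta_2$.

\begin{lemma}\label{LemParts}
Let $\alpha_j,\beta_j:\mathbb{R}\to\mathbb{C}^N$, $j\in\mathbb{Z}$, be continuous, and let $\Omega_j$ be matrix-valued functions such that
\begin{equation}\label{Omegarel}
\Omega_j'=\alpha_j\beta_j^{\mathsf T},\qquad\Omega_j-\Omega_{j+1}=\alpha_j\beta_{j+1}^{\mathsf T}.
\end{equation}
Then, for $a\le a'$ and $k\ge0$,
\begin{equation}\label{parts}
\int_{a<x_1<\dots<x_k<a'}\ \prod_{j=1}^k\big\langle\alpha_{n+j}(x_j)\beta_{n+j}(x_j)^{\mathsf T}\big\rangle\,d^kx=\frac1{k!}\big\langle\Omega_{n+k}(a')-\Omega_{n+1}(a)\big\rangle^k.
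\end{equation}
\end{lemma}

With this lemma, all the integrations can be collected into one determinant. Put $n_0=0$, $E_0=1$ and
\begin{equation}\label{Efinite}
E_r(z)=z^{n_r}\exp\big(\tfrac12t_{\ell(r)}z^2-a_rz\big).
\end{equation}
Fix $\pi\in\cM$, $\lambda\in\gamma_1^\nu$ and parameters $u_r,v_r$, and recall (\ref{UV}) and (\ref{Wdef}). Given $c_0\in\cP_N$, set $\xi_0=c_0$ and define for $r=1,\dots,q$
\begin{align}
f_r&=E_r\sum_{s\,:\,\ell(s)<\ell(r)}\xi_s,\label{frdef}\\
b_r(w)&=\int_{\cC}\frac{f_r(z)}{zV_r^-(z)}\db z+v_r(-w)^{\chi_r}\int_{\cC}\frac{f_r(z)}{V_r(z)}\db z,\label{brdef}\\
E_r(w)\xi_r(w)&=\int_{\cC}\frac{\Delta_r(z,w)}{z-w}f_r(z)\db z+U_r^-(w)b_r(w).\label{xidef}
\end{align}
In (\ref{xidef}), $\cC$ is chosen so that $w$ is outside the circle and to the left of the line. By induction, $f_r$ has Gaussian decay in vertical strips, and $\xi_r$ is analytic in $\mathbb{C}\setminus\{0\}$ with a pole of order at most $N$ at the origin. Thus
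\[
Lc_0=[Z]_-,\qquad Z=\xi_0+\dots+\xi_q,
\]
defines a linear map $L$ from $\cP_N$ to itself. Its determinant is a polynomial in $u$ and $v$.

\begin{lemma}\label{LemCB}
Let $C_\pi(\lambda)$ be the coefficient of $\prod_{r=1}^qu_r^{N-n_r}v_r$ in $\det L$. Then
\begin{equation}\label{PCB}
P(\mathbf{n},\mathbf{a})=\sum_{\pi\in\cM}\sgn\pi\int_{\gamma_1^\nu}C_\pi(\lambda)\prod_{r\in\cA}\lambda_r^{n_r-n_{\pi(r)}-1}\db\lambda.
\end{equation}
\end{lemma}

The next step is to pass to a Fredholm determinant. Choose $d_1>\dots>d_q>1>\rho_0>\dots>\rho_q>0$. Define $D_\pi(\lambda,u)$ as in (\ref{Jdef})--(\ref{Ddef}), with three changes: $\cE_r$ is replaced by $E_r$, the left and right contours of $\Sigma_r$ are $\gamma_{\rho_r}$ and $\Gamma_{d_r}$, and $z^j$ is replaced by $z^{-j}$ in $\Lambda$.

\begin{lemma}\label{LemFredholm}
If all $u_r\ne0$, the coefficient of $v_1\cdots v_q$ in $\det L$ equals
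\begin{equation}\label{detLD}
(-1)^{q-\nu}\prod_{r=1}^qu_r^{N-n_r+\chi_r}\prod_{r\in\cA}\lambda_r^{n_{\pi(r)}-n_r+1}\ D_\pi(\lambda,u).
\end{equation}
\end{lemma}

The powers of $\lambda_r$ in (\ref{PCB}) and (\ref{detLD}) cancel, and we arrive at an exact formula for the geodesic tree in Brownian last-passage percolation,
\begin{equation}\label{finite}
P(\mathbf{n},\mathbf{a})=(-1)^{q-\nu}\sum_{\pi\in\cM}\sgn\pi\int_{\gamma_1^\nu}\db\lambda\int_{\gamma_1^q}\db u\ D_\pi(\lambda,u)\prod_{r=1}^qu_r^{\chi_r-1}.
\end{equation}

Let $T\to\infty$ through the integers, and consider the scaling
\begin{equation}\label{scaling}
t_k=T\tau_k,\qquad n_r=t_{\ell(r)}+2T^{2/3}x_r^T,\qquad a_r=t_{\ell(r)}+n_r+T^{1/3}h_r^T.
\end{equation}

\begin{lemma}\label{LemScaling}
The formula (\ref{ftree}) defines a continuous function on $\cO$ that does not depend on $d$. Suppose that $x_r^T\to x_r$ and $h_r^T\to h_r$ for all $r$, where the limit is a point of $\cO$. Then the assumptions on $\mathbf{n}$ and $\mathbf{a}$ hold for large $T$, and
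\[
\lim_{T\to\infty}(2T^{2/3})^\nu\,T^{q/3}P(\mathbf{n},\mathbf{a})=\ft.
\]
\end{lemma}

For a tip $r$ let $\mathsf{n}_r=\lfloor t_{\ell(r)}+2T^{2/3}x_r\rfloor$, and for $r\in\cA$ let $\mathsf{n}_r=\Phi^{(\ell(r)+1)}(\mathsf{n}_{\pi_0(r)})$. Let $\mathsf{X}_r^T$ and $\mathsf{H}_r^T$ be the values of $x_r^T$ and $h_r^T$ in (\ref{scaling}) that correspond to $n_r=\mathsf{n}_r$ and $a_r=G(t_{\ell(r)},\mathsf{n}_r)$.

\begin{lemma}\label{LemWeak}
As $T\to\infty$, $(\mathsf{X}_r^T,\mathsf{H}_r^T)_{1\le r\le q}$ converges in distribution to $(\mathsf{X}_r,\mathsf{H}_r)_{1\le r\le q}$.
\end{lemma}

Now let $\varphi$ be continuous with compact support in $\cO$. By (\ref{Pdef}), $\mathbb{E}\varphi(\mathsf{X}^T,\mathsf{H}^T)$ is obtained by summing $\varphi P$ over $n_r$, $r\in\cA$, and integrating over $\mathbf{a}$. Since Lemma \ref{LemScaling} holds along every convergent sequence, the convergence there is uniform on the support of $\varphi$. The lattice of values of $x_r^T$ has spacing $1/(2T^{2/3})$, so the expectation tends to $\int\varphi\ft$. By Lemma \ref{LemWeak} it also tends to $\mathbb{E}\varphi(\mathsf{X},\mathsf{H})$. This proves Theorem \ref{ThMain}.

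\section{Proof of Lemmas}\label{secprooflemmas}

This section contains the proofs of the statements about finite $N$.

\begin{proof}[Proof of Proposition \ref{PropTransition}]
\emph{Step 1: Interfaces.} The process (\ref{Xdef}) is a system of reflected Brownian motions. We have $X_j=x_j+B_j+A_j$, where $A_1=0$ and
\[
A_j(t)=\max_{s\le t}\big(X_{j-1}(s)-x_j-B_j(s)\big)_+
\]
increases only when $X_j=X_{j-1}$. For $1\le k\le N+1$ we define a process $\kappa^k$ that starts at $k$, and jumps from $j$ to $j+1$ as soon as $X_j=X_{j-1}$. More precisely, $\kappa^1\equiv1$, $\kappa^{N+1}\equiv N+1$, and for $2\le k\le N$ we put $s_{k-1}=0$, $s_{N+1}=\infty$,
\[
s_j=\inf\{s\ge s_{j-1}\,;\,X_j(s)=X_{j-1}(s)\}\quad(k\le j\le N),\qquad\kappa^k(s)=\min\{j\ge k\,;\,s_j>s\}.
\]
Two of these processes stay together once they have met. We claim that, when the maximizers in (\ref{Xdef}) are unique,
\begin{equation}\label{duality}
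\Phi_t(l)\ge k\quad\Longleftrightarrow\quad\kappa^k(t)\le l.
\end{equation}

Only $2\le k\le l$ needs an argument. Let $X_j^+$ and $X_j^-$ be the maximum in (\ref{Xdef}) restricted to starting lines $\ge k$ and $<k$ respectively. It suffices to show that $X_j=X_j^+$ on $[0,s_j]$ and $X_j=X_j^-$ on $[s_j,\infty)$ for $j\ge k$. We use induction on $j$, starting from $X_k(0)=X_k^+(0)$ and $X_{k-1}=X_{k-1}^-$. The formula for $A_j$ and the induction hypothesis give $X_j=X_j^+$ on $[0,s_{j-1}]$. On $[s_{j-1},s_j]$ the process $A_j$ is constant, so the maximum is still attained by a path that starts on a line $\ge k$. If $t\ge s_j$, let $s\in[s_j,t]$ be the last time when $X_j=X_{j-1}$. Then $X_j(t)=X_{j-1}^-(s)+B_j(t)-B_j(s)\le X_j^-(t)$. This proves (\ref{duality}). In particular, $\Phi_t$ is non-decreasing.

\emph{Step 2: A Laurent polynomial.} For $\sigma\in S_N$, $1\le k\le N+1$ and $1\le l\le N$, let
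\begin{equation}\label{Rdef}
R_\sigma(k,l)=\Res_{\lambda=0}\ \lambda^{k-l-1}\frac{\prod_{i:\sigma(i)<l}(\lambda-z_i)}{\prod_{i<k}(\lambda-z_i)}.
\end{equation}
This is a Laurent polynomial in $z_1,\dots,z_N$, and $R_{\mathrm{id}}(k,l)=1(k\le l)$. For any $\mathbf{k}\in\{1,\dots,N+1\}^m$ put $R_\sigma(\mathbf{k})=\det(R_\sigma(k_a,l_b))_{1\le a,b\le m}$. We will need that
\begin{equation}\label{nopole}
\text{if }\sigma(i)\ge i,\text{ then }z_i^{\sigma(i)-i}R_\sigma(\mathbf{k})\text{ contains no negative power of }z_i.
\end{equation}
To see this, fix non-zero values of the other variables and let $z_i$ be small. Write the residue in (\ref{Rdef}) as an integral over a fixed small circle around $0$ and $z_i$, minus the residue at $\lambda=z_i$. The integral is analytic at $z_i=0$. The function in (\ref{Rdef}) is a product of a factor that depends on $k$, with at most a simple pole at $z_i$, and a factor that depends on $l$ and is regular there. Hence the residues at $z_i$ form a matrix of rank at most one. Its entries vanish unless $i<k$ and $l\le\sigma(i)$, and in that case they are $O(z_i^{k-l-1})=O(z_i^{i-\sigma(i)})$. A determinant is affine in a perturbation of rank one, so $R_\sigma(\mathbf{k})=O(z_i^{i-\sigma(i)})$, which is (\ref{nopole}).

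\emph{Step 3: A martingale.} Define
\begin{equation}\label{Psi1}
\Psi_{\mathbf{k}}(t,\mathbf{x},\mathbf{y})=\sum_{\sigma\in S_N}\sgn\sigma\int_{\Gamma_{-2}^N}R_\sigma(\mathbf{k})\prod_{i=1}^Nz_i^{\sigma(i)-i}e^{tz_i^2/2-(y_{\sigma(i)}-x_i)z_i}\db z.
\end{equation}
It is antisymmetric in $\mathbf{k}$. If we expand $R_\sigma(\mathbf{k})$ and write the residues as integrals over $\gamma_1$, we see that $\Psi_{\mathbf{k}}$ is given by (\ref{Trans}) with $Q_{ij}(y)$ replaced by
\begin{equation}\label{Psi2}
\int_{\Gamma_{-2}}z^{j-i}e^{tz^2/2-yz}\prod_{a=1}^m(\lambda_a-z)^{1(j<l_{\pi(a)})-1(i<k_a)}\db z.
\end{equation}
On the hyperplane $x_i=x_{i-1}$, $2\le i\le N$, the following holds.
\begin{itemize}
\item[(a)] If no $k_a$ equals $i$, then $\partial_{x_i}\Psi_{\mathbf{k}}=0$. Indeed, the derivative multiplies the integrand in row $i$ by $z$, which makes this row equal to row $i-1$.
\item[(b)] If exactly one $k_a$ equals $i$, then $\Psi_{\mathbf{k}}=\Psi_{\mathbf{k}+\mathbf{e}_a}$. Indeed, in the difference the integrand in row $i$ is multiplied by $1-\lambda_a/(\lambda_a-z)=-z/(\lambda_a-z)$, which makes this row equal to minus row $i-1$.
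\end{itemize}

Let $\varphi$ be smooth with compact support in the interior of $\mathbb{W}_N$, and put $\psi_{\mathbf{k}}(t,\mathbf{x})=\int\Psi_{\mathbf{k}}(t,\mathbf{x},\mathbf{y})\varphi(\mathbf{y})d\mathbf{y}$. Consider the contribution of one $\sigma$ and one monomial $\prod z_i^{\mu_i}$ of the integrand in (\ref{Psi1}). It solves the heat equation in $\mathbb{R}^N$. Up to a constant, its initial value is obtained from $\varphi$ by differentiating $\mu_i$ times at $y_{\sigma(i)}=x_i$ if $\mu_i\ge0$, and by integrating $|\mu_i|$ times over $y_{\sigma(i)}>x_i$ if $\mu_i<0$. Thus $\psi_{\mathbf{k}}$ is smooth up to $t=0$, and its derivatives grow at most polynomially in $\mathbf{x}$.

This initial value vanishes at $\mathbf{x}$ unless there is a $\mathbf{y}$ in the support of $\varphi$ with $y_{\sigma(i)}\ge x_i$ for all $i$, and with equality if $\mu_i\ge0$. Suppose that $\sigma\ne\mathrm{id}$ and $\mathbf{x}\in\mathbb{W}_N$. Let $i$ be the smallest index moved by $\sigma$. Then $\sigma(i)>i$ and $i'=\sigma^{-1}(i)>i$, and $\mu_i\ge0$ by (\ref{nopole}). We would get $y_{\sigma(i)}=x_i\le x_{i'}\le y_i$, which is impossible. Hence
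\begin{equation}\label{initial}
\psi_{\mathbf{k}}(0,\mathbf{x})=\varphi(\mathbf{x})\det\big(1(k_a\le l_b)\big),\qquad\mathbf{x}\in\mathbb{W}_N.
\end{equation}

Let $\kappa=(\kappa^{k_1},\dots,\kappa^{k_m})$ and consider $\psi_{\kappa(s)}(t-s,\mathbf{X}(s))$, $0\le s\le t$. There are at most $mN$ jumps, and we perform simultaneous jumps one at a time. By (b), a jump from a state with distinct components does not change the value. After two components have met, the value is zero by antisymmetry. Between jumps, the finite variation part in It\^o's formula is $\sum_i\partial_{x_i}\psi_{\kappa}\,dA_i$. The $i$th term vanishes by (a) if $i$ is not a component of $\kappa$, and if it is a component then $A_i$ is constant. The process is therefore a local martingale, and by the polynomial bounds a martingale. From (\ref{initial}) and (\ref{duality}) we obtain
\[
\psi_{\mathbf{k}}(t,\mathbf{x})=\mathbb{E}\big[\varphi(\mathbf{X}(t))\det\big(1(\Phi_t(l_b)\ge k_a)\big)\big].
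\]

Now take the difference between $k_a$ and $k_a+1$ for each $a$. The determinant becomes $\det(1(\Phi_t(l_b)=k_a))$. For increasing $\mathbf{k}$ this equals $\prod_a1(\Phi_t(l_a)=k_a)$, since $\Phi_t$ is non-decreasing. As $\mathbf{X}(t)$ has a density, \cite{Warr}, the boundary of $\mathbb{W}_N$ has no mass. So the density we are looking for is (\ref{Psi1}) with $R_\sigma(\mathbf{k})$ replaced by $\det(R'_\sigma(k_a,l_b))$, where
\begin{equation}\label{Rprime}
R'_\sigma(k,l)=R_\sigma(k,l)-R_\sigma(k+1,l)=\Res_{\lambda=0}\ \lambda^{k-l-1}(-z_k)\prod_{i=1}^N(\lambda-z_i)^{1(i>k)-1(\sigma(i)\ge l)}.
\end{equation}

\emph{Step 4: The contours.} Since (\ref{Rprime}) is a Laurent polynomial, we may replace each $\Gamma_{-2}$ by $\cC$. Let $R''_\sigma$ be (\ref{Rprime}) with the residue replaced by the integral over $\gamma_1$. We claim that $R'_\sigma$ can be replaced by $R''_\sigma$. Fix $\sigma$, and fix which of the variables lie on the circle in $\cC$. Call $i$ active if $i\le k_m$ and $\sigma(i)\ge l_1$. Only active indices give poles $\lambda=z_i$, so $R'_\sigma=R''_\sigma$ if no active variable lies on the circle. If an active $z_i$ does lie on the circle, then $\sigma(i)\ge i$, and the $z_i$-integral vanishes in both versions. For $R'_\sigma$ this follows from (\ref{nopole}), and for $R''_\sigma$ it holds because $R''_\sigma$ is analytic in $|z_i|<1$. This proves the claim. Expanding $\det(R''_\sigma(k_a,l_b))$ and summing over $\sigma$ gives (\ref{Trans}).
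\end{proof}

\begin{proof}[Proof of Lemma \ref{LemParts}]
We use induction on $k$, the case $k=0$ being trivial. If $k\ge1$, both sides vanish at $a'=a$, because $\Omega_{n+k}(a)-\Omega_{n+1}(a)$ is a sum of $k-1$ matrices of rank at most one. By the induction hypothesis, the derivative of the left side with respect to $a'$ is
\[
\frac1{(k-1)!}\big\langle\alpha_{n+k}(a')\beta_{n+k}(a')^{\mathsf T}\big\rangle\big\langle\Omega_{n+k-1}(a')-\Omega_{n+1}(a)\big\rangle^{k-1}.
\]
Here we may replace $\Omega_{n+k-1}(a')$ by $\Omega_{n+k}(a')$, since the difference $\alpha_{n+k-1}\beta_{n+k}^{\mathsf T}$ is annihilated by the first factor. The result is the derivative of the right side.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemCB}]
Insert (\ref{Trans}) for each of the $p$ time intervals. The permutations combine into $\pi\in\cM$, and the powers of $\lambda$ into the product in (\ref{PCB}). For $1\le j\le N$, let $V_{k,j}=V_r$, where $r$ is the last node on level $k$ with $n_r\le j$. Let $U_{k,j}=U_r$, where $r$ is the last node on level $k$ with $n_r<j$. If there is no such node, the polynomial is $1$. Let $\mathbf{F}_k(z)$ be the column vector whose $i$th entry is $e^{t_kz^2/2}\sum_{\ell(s)<k}\xi_s(z)$, computed with $c_0=z^{-i}$.

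We integrate over one level at a time. We claim that, when the levels below $k$ have been integrated out, the product of the first $k$ determinants has become the coefficient of $\prod_{1\le\ell(r)<k}u_r^{N-n_r}v_r$ in the determinant with columns
\begin{equation}\label{columns}
\int_{\cC}z^je^{-zx_j}\frac{\mathbf{F}_k(z)}{V_{k,j}(z)}\db z,\qquad1\le j\le N.
\end{equation}
Here $\mathbf{x}$ is the configuration at time $t_k$. For $k=1$ this is (\ref{Trans}) with $m=0$.

Assume the claim for $k$. If $k<p$, and $\mathbf{y}$ is the configuration at time $t_{k+1}$, then the next determinant has rows
\begin{equation}\label{rows}
\int_{\cC'}w^{-j}e^{wx_j}U_{k,j}(w)\mathbf{H}(w)^{\mathsf T}\db w,\qquad H_i(w)=\frac{w^ie^{(t_{k+1}-t_k)w^2/2-y_iw}}{V_{k+1,i}(w)},
\end{equation}
with an extra factor $(-w)^{\chi_r}$ in row $j=n_r$ for each node $r$ on level $k$. The contour $\cC'$ is of the same type as $\cC$ and lies between its two components. We have kept the factors $u_r$ in $U_{k,j}$, which multiplies the determinant by $\prod_{\ell(r)=k}u_r^{N-n_r}$. If $k=p$, we insert the factor $1$, written as the determinant with rows (\ref{rows}) where $H_i(w)=w^{i-1}$ and $\cC'$ is a counterclockwise circle. Apart from the $u_r$, this matrix is triangular with ones on the diagonal.

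The fixed coordinates $x_{n_r}=a_r$ divide the others into groups, on each of which $U=U_{k,j}$ and $V=V_{k,j}$ do not depend on $j$. The columns (\ref{columns}) grow at most polynomially as $x_j\to\infty$, and so do the rows (\ref{rows}) as $x_j\to-\infty$. In the lowest group $U=V=1$, so we can move $\cC$ far to the left, and the columns decay faster than any exponential at $-\infty$. In the highest group $U\mathbf{H}$ has no poles on $\gamma_1$, so for $k<p$ the rows decay in the same way at $+\infty$. For $k=p$ the highest group is empty, since $n_q=N$. The integral over $\mathbf{x}$ thus converges absolutely, uniformly in $\lambda$ and for bounded $u,v$. It therefore commutes with the $\lambda$-integrals and with the extraction of coefficients.

Within one group, write (\ref{columns}) as $\alpha_j(x_j)$ and (\ref{rows}) as $\beta_j(x_j)^{\mathsf T}$, and use the same $U$ and $V$ to define $\alpha_j,\beta_j$ for all $j$. Then (\ref{Omegarel}) is satisfied by
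\begin{equation}\label{Omega}
\Omega_j(x)=-\int_{\cC'}\db w\int_{\cC}\db z\,\Big(\frac zw\Big)^j\frac{e^{(w-z)x}}{z-w}\,\frac{U(w)}{V(z)}\,\mathbf{F}_k(z)\mathbf{H}(w)^{\mathsf T}.
\end{equation}
In the highest group, for $k<p$, we can deform $\cC'$ to $\Gamma_{-2}$, which shows that $\Omega_j(\infty)=0$. For $k=p$ we take this as a definition, which is harmless since the group is empty. In the lowest group we deform $\cC$ to $\Gamma_{-2}$, crossing the pole $z=w$, and find $\Omega_j(-\infty)=-\int_{\cC'}\mathbf{F}_k\mathbf{H}^{\mathsf T}\db w$.

Write the product of the two determinants as in (\ref{grassmann}). The fixed coordinate $n_r$ gives a factor $\langle M_r^0\rangle$, where $M_r^0$ is the product of column $n_r$ and row $n_r$. By Lemma \ref{LemParts}, a group $g$ with $N_g$ particles gives $\langle M_g\rangle^{N_g}/N_g!$. If the group lies between the nodes $r$ and $r+1$, then $M_g=\Omega_{n_{r+1}-1}(a_{r+1})-\Omega_{n_r+1}(a_r)$, and for the outer groups one of the two terms is the limit at $\pm\infty$. We may change $\Omega_{n_r+1}(a_r)$ to $\Omega_{n_r}(a_r)$, because the difference has the same column vector $\alpha_{n_r}(a_r)$ as $M_r^0$.

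The product of all these factors is one term in the multinomial expansion of $\langle M\rangle^N/N!$, where
\[
M=\sum_gM_g+\sum_{\ell(r)=k}v_rM_r^0.
\]
Different terms of the expansion contain different monomials in the variables $u_r,v_r$ of level $k$. Hence the integral over $\mathbf{x}$ is the coefficient of $\prod_{\ell(r)=k}u_r^{N-n_r}v_r$ in $\det M$.

It remains to compute $M$. Collecting the terms that belong to each node, we get $M=\int_{\cC'}\tilde{\mathbf{F}}\mathbf{H}^{\mathsf T}\db w$, where
\[
\tilde{\mathbf{F}}(w)=\mathbf{F}_k(w)+\sum_{\ell(r)=k}\int_{\cC}\Big(\frac zw\Big)^{n_r}e^{(w-z)a_r}
\left(\frac{W_r-\frac wzW_r^-}{z-w}+v_r(-w)^{\chi_r}\frac{U_r^-(w)}{V_r(z)}\right)\mathbf{F}_k(z)\db z.
\]
Since $(W_r-\frac wzW_r^-)/(z-w)=\Delta_r/(z-w)+W_r^-/z$, a comparison with (\ref{frdef})--(\ref{xidef}) shows that $\tilde{\mathbf{F}}$ has the entries $e^{t_kw^2/2}\sum_{\ell(s)\le k}\xi_s(w)$. For $k<p$ this is the claim for $k+1$. For $k=p$ it says that $M_{ij}$ is the coefficient of $w^{-j}$ in $e^{t_pw^2/2}Z(w)$ when $c_0=w^{-i}$. The map $c\mapsto[e^{t_pw^2/2}c]_-$ on $\cP_N$ has determinant $1$, so $\det M=\det L$.
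\end{proof}

Before the next proof we check that the Fredholm determinants make sense.

\begin{lemma}\label{LemTrace}
After conjugation by $e^{|w|}$, the operators that define $\cD_\pi$ and $D_\pi$ differ from the identity by trace-class operators.
\end{lemma}

\begin{proof}
Each $J_{s,r}$ has Gaussian decay along the unbounded contours. In the case of $\cD_\pi$ this follows from (\ref{dcondition}) and the ordering of the $x_r$ within a level. The kernels $S$ and $\Lambda$ then give bounded operators of finite rank. A non-zero block of $K$ connects two contours at positive distance from each other. Write $(z-w)^{-1}=\pm\int(z-\zeta)^{-1}(\zeta-w)^{-1}\db\zeta$, where $\zeta$ runs over a line or circle that separates them. As $\Delta_r(z,w)$ is a sum of two products of polynomially bounded functions of one variable, the conjugated block is a sum of two products of Hilbert--Schmidt operators.
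\end{proof}

\begin{proof}[Proof of Lemma \ref{LemFredholm}]
We will write both sides as determinants of linear forms on the same finite-dimensional space. Regard $c_r\in\cP_{N-n_r}$, $0\le r\le q$, and the coefficients of $b_r(w)=\sum_{j=0}^{\chi_r}b_{r,j}w^j$, $1\le r\le q$, as independent variables. Keep $\xi_0=c_0$ and (\ref{frdef}), drop (\ref{brdef}), and replace (\ref{xidef}) by
\begin{equation}\label{xifree}
E_r(w)\xi_r(w)=\int_{\Gamma_{d_r}}\frac{\Delta_r(z,w)}{z-w}f_r(z)\db z-\int_{\gamma_{\rho_r}}\frac{\Delta_r(z,w)}{z-w}c_r(z)\db z+U_r^-(w)b_r(w),
\end{equation}
for $w$ between the contours, and by analytic continuation elsewhere. The poles of the $\xi_r$ still have order at most $N$, so
\[
e_r=c_r-[f_r]_-\in\cP_{N-n_r},\qquad1\le r\le q.
\]
If $e_r=0$, then (\ref{xifree}) is the same as (\ref{xidef}).

Consider the following linear forms in $(c,b)$: the coefficients of $[Z]_-$, those of $e_1,\dots,e_q$, and those of the differences between the left and right sides of (\ref{brdef}). Since $f_r$ depends only on variables from lower levels, the block corresponding to $(c_r,b_r)_{r\ge1}$ is unipotent. Its Schur complement is $L$, so the forms have determinant $\det L$. Each $v_r$ occurs in a single row. Thus the coefficient of $v_1\cdots v_q$ is the determinant of the forms $[Z]_-,e_1,\dots,e_q$ together with
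\begin{equation}\label{rowsL}
-\int_{\cC}\frac{f_r}{V_r}\db z\quad(r\notin\cA),\qquad\qquad
b_{r,0}-\int_{\cC}\frac{f_r}{zV_r^-}\db z,\quad\int_{\cC}\frac{f_r}{V_r}\db z\quad(r\in\cA).
\end{equation}

Next we reduce $D_\pi$. Consider the subspace where, for each $r$, the component on $\gamma_{\rho_r}$ has no Fourier modes $w^{-j}$ with $j>N-n_r$. This subspace is invariant. On the quotient only the part of $K$ from circles to circles acts, and it is strictly triangular in $r$. We may therefore restrict the operator to the subspace.

There we write the component on $\gamma_{\rho_r}$ as $-c_r+c_r^+$, where $c_r\in\cP_{N-n_r}$ and $c_r^+$ has only non-negative modes. By the ordering of the radii, $K$ annihilates $c_r^+$. Hence the block that corresponds to the $c_r^+$ and the components on the lines is unipotent, and we can eliminate these variables by solving their equations. By (\ref{kernels}), (\ref{frdef}) and (\ref{xifree}), the solution has the component $f_r$ on $\Gamma_{d_r}$, and $c_r^+=g_r-[g_r]_-$, where
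\[
g_r=\frac{E_r}{W_r}(Z-Z_r),\qquad Z_r=\xi_0+\dots+\xi_r.
\]
Here and below, $W_r$, $W_r^-$ and $\Delta_r$ are evaluated at $(w,w)$. It follows that $D_\pi$ is the determinant of the forms $c_r+[g_r]_-$, $0\le r\le q$, together with
\begin{equation}\label{rowsD}
\Lambda_{r,j}=\int_{\Gamma_{d_r}}\frac{f_r}{z^jV_r}\db z+\int_{\gamma_{\rho_r}}\frac{c_r^+-c_r}{z^jV_r}\db z,\qquad(r,j)\in\mathcal{I}.
\end{equation}

We now compare the two systems of forms. Write $\equiv$ for equality up to functions that are analytic at $0$. From (\ref{xifree}),
\begin{equation}\label{congr}
E_s\xi_s\equiv\Delta_sc_s\equiv\Delta_s(f_s+e_s),\qquad s\ge1.
\end{equation}
If $s\le r$ are on the same level, then $E_r/E_s$ is analytic and $f_r=f_sE_r/E_s$. The sum of $\Delta_s$ over these $s$ telescopes to $W_r-1$. Hence $E_rZ_r\equiv W_rf_r+\sum_s\Delta_se_sE_r/E_s$, and
\[
c_r+[g_r]_-=\Big[\frac{W_r^-}{W_r}e_r\Big]_-+\Big[\frac{E_r}{W_r}[Z]_-\Big]_--\sum_{\substack{s<r\\ \ell(s)=\ell(r)}}\Big[\frac{\Delta_sE_r}{W_rE_s}e_s\Big]_-,\qquad r\ge1.
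\]
Also, $c_0+[g_0]_-=[Z]_-$. So the forms $c_r+[g_r]_-$ are obtained from $[Z]_-,e_1,\dots,e_q$ by a triangular transformation. The reciprocal of its determinant is
\begin{equation}\label{vacuum}
\prod_{r=1}^q\Big(\frac{W_r(0,0)}{W_r^-(0,0)}\Big)^{N-n_r}=\prod_{r=1}^qu_r^{N-n_r}\prod_{r\in\cA}\lambda_r^{n_{\pi(r)}-n_r}.
\end{equation}

By row operations, it is enough to compare (\ref{rowsL}) and (\ref{rowsD}) on the subspace where $[Z]_-=0$ and all $e_r=0$. On this subspace $c_r^+-c_r=g_r$ and $\Lambda_{r,0}=\int_{\cC}f_r/V_r\db z$. Since $0<n_1<\dots<n_q$, we have $E_rZ=O(w)$, and (\ref{congr}) gives $E_rZ_{r-1}=W_r^-f_r+O(w)$. Write $\mathsf{C}\phi(w)=\int_{\cC}\phi(z)(z-w)^{-1}\db z$. Then (\ref{xidef}) yields
\[
-\frac{g_r}{V_r}=\mathsf{C}\Big(\frac{f_r}{V_r}\Big)+\frac{U_r^-}{U_r}\left\{\frac{f_r}{V_r^-}-\mathsf{C}\Big(\frac{f_r}{V_r^-}\Big)+b_r\right\}+O(w).
\]
The function $\mathsf{C}\phi$ has principal part $[\phi]_-$ and constant term $\int_{\Gamma_{d_r}}\phi(z)z^{-1}\db z$. Consequently $\phi-\mathsf{C}\phi$ is analytic at $0$, with the value $-\int_{\cC}\phi(z)z^{-1}\db z$. Taking constant terms, we find for $r\in\cA$ that
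\[
b_{r,0}-\int_{\cC}\frac{f_r}{zV_r^-}\db z=-u_r\lambda_r\Lambda_{r,1}.
\]
The rows (\ref{rowsL}) are thus $-\Lambda_{r,0}$ for a tip, and $(-u_r\lambda_r\Lambda_{r,1},\Lambda_{r,0})$ for $r\in\cA$. Compared with (\ref{rowsD}), this gives the factor $(-1)^{q-\nu}\prod_{r\in\cA}u_r\lambda_r$. Multiplying by (\ref{vacuum}) we obtain (\ref{detLD}).
\end{proof}

\section{Asymptotic analysis}\label{secasymptotics}

We turn to Lemmas \ref{LemScaling} and \ref{LemWeak}. The first of them rests on two further lemmas. Put $\epsilon=T^{-1/3}$ and choose
\[
d_r=1+\epsilon(d-r),\qquad\rho_r=1-\epsilon(d+r).
\]
We substitute $1+\epsilon z$, $1+\epsilon w$ and $1+\epsilon\lambda_r$ for $z$, $w$ and $\lambda_r$. The right contour of $\Sigma_r$ becomes $w=d-r+\mathrm{i}y$, $y\in\mathbb{R}$. The left contour and the $\lambda$-contour become
\begin{equation}\label{param}
w=\frac{\rho_re^{\mathrm{i}\epsilon y}-1}{\epsilon},\qquad\lambda=\frac{e^{\mathrm{i}\epsilon y}-1}{\epsilon},\qquad|y|\le\pi/\epsilon.
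\end{equation}
They converge to $\Gamma_{-d-r}$ and $\Gamma_0$. All these contours are at distance at least $1$ from each other. On them $|dw/dy|\le1$, $|w|\le C(1+|y|)$, $|d\lambda/dy|=1$ and $|\lambda|\ge2|y|/\pi$. Let $E_r^T(w)=E_r(1+\epsilon w)/E_r(1)$.

\begin{lemma}\label{LemEst}
Under the assumptions of Lemma \ref{LemScaling}, $E_r^T\to\cE_r$ uniformly on compact sets. There are constants $C,c>0$ such that, for large $T$,
\begin{equation}\label{Eest}
|E_s^T(w)/E_r^T(w)|\le Ce^{-cy^2}
\end{equation}
on the right contour of $\Sigma_s$ if $\ell(r)<\ell(s)$, and on the left contour of $\Sigma_s$ if $r>s$.
\end{lemma}

\begin{proof}
By (\ref{scaling}),
\[
\log E_r^T(w)=n_r\big(\log(1+\epsilon w)-\epsilon w\big)+\tfrac12t_{\ell(r)}\epsilon^2w^2-h_r^Tw,
\]
and Taylor's formula gives the limit. For two distinct nodes, let $F(z)=z^ne^{tz^2/2-az}$ be the function (\ref{Efinite}) of the later node divided by that of the earlier one, so that $n>0$ and $t\ge0$. Let $\bar\tau$ and $\bar x$ be the corresponding differences of the limiting times and positions. The inequalities $\log(1+x)\le x$ and $\sin^2\vartheta\le2(1-\cos\vartheta)$ give, for $\rho>0$,
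\[
\frac{|F(\rho+\mathrm{i}\epsilon y)|}{F(\rho)}\le e^{-\frac12(t-n\rho^{-2})\epsilon^2y^2},\qquad
\frac{F(\rho)}{|F(\rho e^{\mathrm{i}\epsilon y})|}\le e^{-\rho(a-2t\rho)(1-\cos\epsilon y)}.
\]
In the first bound we take $\rho=1+\epsilon(d-s)$, and in the second $\rho=1-\epsilon(d+s)$. Then
\[
\epsilon^2(t-n\rho^{-2})\to2\big((d-s)\bar\tau-\bar x\big),\qquad\epsilon^2(a-2t\rho)\to2\big((d+s)\bar\tau+\bar x\big).
\]
If the levels differ, both limits are positive by (\ref{dcondition}). If they are equal, only the second bound is needed, and then $\bar x>0$. Since $F(\rho)/F(1)$ has a positive limit and $1-\cos\vartheta\ge2\vartheta^2/\pi^2$ for $|\vartheta|\le\pi$, we get (\ref{Eest}).
\end{proof}

The kernels do not decay in $\lambda$. The decay comes instead from a homogeneity of the $u$-integral.

\begin{lemma}\label{LemHom}
Fix $r\in\cA$ and $c\ne0$. If the factors $\lambda_r-w$ and $\lambda_r-z$ in (\ref{UV}) are multiplied by $c$, then the integral over $u$ in (\ref{ftree}) or (\ref{finite}) is multiplied by $c^{-2}$.
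\end{lemma}

\begin{proof}
The determinant is analytic in $u\in(\mathbb{C}\setminus\{0\})^q$, so the radii of the $u$-contours do not matter. Put $s=\pi(r)$, and substitute $u_r/c$ for $u_r$ and $cu_s$ for $u_s$. This restores all the functions $W$ and $W^-$, and it multiplies the measure $\prod u_i^{\chi_i-1}\db u$ by $c^{\chi_s-1}$. For a node after $s$ on the same level, the columns of $S$ are multiplied by $c$ and the rows of $\Lambda$ are divided by $c$, which has no net effect. The $1+\chi_s$ rows of $\Lambda$ that belong to $s$ are divided by $c$. Nothing else changes, so the total factor is $c^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemScaling}]
The assumptions on $\mathbf{n}$ and $\mathbf{a}$ follow at once from (\ref{scaling}). In $D_\pi$ we conjugate all components that belong to the node $r$ by $E_r(1)$, which turns $E_r$ into $E_r^T$. For $r\in\cA$ we subtract the column $(r,0)$ of $S$ from the column $(r,1)$, and likewise for the rows of $\Lambda$. After the substitution, $w-1$ has become $\epsilon w$, and $z^{-1}-1$ has become $-\epsilon z/(1+\epsilon z)$. Every row of $\Lambda$ also gets a factor $\epsilon$ from $\db z$, whereas $\db z/(z-w)$ is unchanged. Altogether we can take out the factor $(-1)^\nu\epsilon^{q+3\nu}$.

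The linear factors in (\ref{UV}) have been multiplied by $\epsilon$. By Lemma \ref{LemHom} we can replace this multiplier by $(1+|\lambda_r|)^{-1}$, at the cost of a factor $\epsilon^{-2}(1+|\lambda_r|)^{-2}$. Each $\db\lambda_r$ gives another factor $\epsilon$. Thus (\ref{finite}) becomes
\begin{equation}\label{rescaled}
2^\nu\epsilon^{-q-2\nu}P(\mathbf{n},\mathbf{a})=(-1)^q2^\nu\sum_{\pi\in\cM}\sgn\pi\int\prod_{r\in\cA}\frac{\db\lambda_r}{(1+|\lambda_r|)^2}\int_{\gamma_1^q}\db u\ D_\pi^T\prod_{r=1}^qu_r^{\chi_r-1}.
\end{equation}
Here $D_\pi^T$ is defined as in (\ref{Ddef}), with the rescaled contours, with $E_r^T$ for $\cE_r$, with $(z/(1+\epsilon z))^j$ for $z^j$ in $\Lambda$, and with the linear factors in (\ref{UV}) divided by $1+|\lambda_r|$.

Since $|\lambda_r-w|\ge1$ on our contours,
\[
\frac1{2+|w|}\le\frac{|\lambda_r-w|}{1+|\lambda_r|}\le1+|w|.
\]
Hence the polynomials $U$ and $V$ and their reciprocals are polynomially bounded, uniformly in $\lambda$, $u$ and $T$. Use the parameter $y$ on each contour, extend the kernels by zero outside the range in (\ref{param}), set $y=0$ on $\mathcal{I}$, and conjugate by $e^{2|y|}$. By Lemma \ref{LemEst}, $D_\pi^T$ is then the Fredholm determinant of a kernel that converges pointwise and is bounded by $Ce^{-|y|-|y'|}$, with $C$ independent of $\lambda$, $u$ and $T$.

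By Hadamard's inequality, the $k$th term of the Fredholm expansion is bounded by $C_1^kk^{k/2}/k!$. So $D_\pi^T$ is uniformly bounded, and it converges for fixed values of the parameters. The weight $(1+|\lambda_r|)^{-2}$ is dominated by an integrable function of $y$, and we can pass to the limit in (\ref{rescaled}). By Lemma \ref{LemHom} again, the limit is (\ref{ftree}), and the $\lambda$-integral there converges absolutely. The left side of (\ref{rescaled}) does not depend on $d$, so neither does the limit. The same bounds hold for the limiting kernel, locally uniformly on $\cO$, which gives the continuity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemWeak}]
We use Theorems 1.5, 1.7 and 1.8 in \cite{DOV}. To translate them to our coordinates we use Brownian scaling, the continuity of $\cL$ and its invariance under $x\mapsto-x$. They then say that the models for $T=1,2,\dots$ can be coupled with $\cL$ so that the following holds.
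\begin{itemize}
\item[(i)] With $n=1+T\tau+2T^{2/3}x$ and $n'=1+T\tau'+2T^{2/3}x'$ positive integers,
\[
T^{-1/3}\big(G(T\tau,n;T\tau',n')-T(\tau'-\tau)-(n'-n)\big)-\cL(x,\tau;x',\tau')\to0
\]
in probability, uniformly on compact subsets of $\{0\le\tau<\tau'\}$.\item[(ii)] For fixed $R\in\mathbb{R}$ and $\tau'>\tau_p$, there are geodesics starting at $(0,1)$ whose line index $n(t)$ satisfies $(n(T\tau)-T\tau)/(2T^{2/3})\to\Pi_{R,\tau'}(\tau)$ almost surely, uniformly for $0\le\tau\le\tau_p$.
\item[(iii)] The law of $\Pi_{R,\tau'}(\tau)-R\tau/\tau'$ does not depend on $R$.
\end{itemize}

By (iii), if $R$ is large then all tips lie strictly between $\Pi_{-R,\tau'}$ and $\Pi_{R,\tau'}$ with probability close to one. The maps $\Phi^{(k)}$ are non-decreasing, so by (ii) the variables $\mathsf{X}_r^T$ are trapped between two convergent sequences with probability close to one. Hence they are tight.

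For $r\in\cA$, the passage time to the tip $r^*$ is the sum of the passage times before and after the point $(t_{\ell(r)},\mathsf{n}_r)$. By (i) and tightness,
\[
\cL(0,0;\mathsf{X}_r^T,\tau_{\ell(r)})+\cL(\mathsf{X}_r^T,\tau_{\ell(r)};x_{r^*},\tau_{\ell(r^*)})\to\cL(0,0;x_{r^*},\tau_{\ell(r^*)})
\]
in probability. The left side is a continuous function of the intermediate position. By uniqueness of the geodesic, it equals the right side only at $\mathsf{X}_r$. Together with tightness this gives $\mathsf{X}_r^T\to\mathsf{X}_r$ in probability, and for tips this holds by definition. Finally, $\mathsf{H}_r^T\to\mathsf{H}_r$ in probability by (i).
\end{proof}

\section{More formulas for the geodesic tree}\label{secmore}

For coalescing Brownian motions, the full law can be expressed through Karlin--McGregor determinants, \cite{Warr}. Theorem \ref{ThAll} is the corresponding statement for geodesics. Its proof is based on the standard normalization procedure for simplicial objects, which we now describe.

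Let $F$ be a function of $m$ variables $\omega_1,\dots,\omega_m$ from an arbitrary set. Put $F_0=F$ and
\begin{equation}\label{recursionF}
F_a=F_{a-1}-F_{a-1}\big|_{\omega_{a+1}=\omega_a},\qquad1\le a\le m-1,
\end{equation}
where the bar means that $\omega_a$ is substituted for $\omega_{a+1}$. The substitution does not affect $\omega_1,\dots,\omega_a$. By induction, $F_a$ therefore vanishes whenever $\omega_b=\omega_{b+1}$ for some $b\le a$. Moreover, $F-F_{m-1}$ is a sum of functions of $m-1$ of the variables, and we can apply the same procedure to each of these. In the end we get
\begin{equation}\label{decomp}
F=\sum_{I}F^I\big((\omega_a)_{a\in I}\big),
\end{equation}
where $I$ runs over the subsets of $\{1,\dots,m\}$ that contain $1$. Each $F^I$ vanishes if two consecutive arguments are equal, and it is a signed sum of copies of $F$ with repeated arguments.

\begin{proof}[Proof of Theorem \ref{ThAll}]
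By the history of a geodesic at level $k$ we mean the list of its positions and passage times at $\tau_1,\dots,\tau_k$. We need three facts, which hold almost surely for the given geodesics. Two of them have the same history at level $k$ if and only if they have the same position at time $\tau_k$. They do not cross. None of them passes through one of the given points that lies on a lower level than its endpoint. The first two facts follow from uniqueness. The third follows from Theorem \ref{ThMain} for the diagram with two nodes and one edge, for which $\cO=\mathbb{R}^3$.

We construct the diagrams from the top down. The nodes on level $p$ are the given points on that level. Suppose that $\mathbb{E}F$ has been written as a finite sum of expectations of the following kind. The levels $k,\dots,p$ of a diagram have been chosen, and the expectation is restricted to the event that the positions are strictly increasing on each of these levels. The integrand is a function of three sets of variables:
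\begin{itemize}
\item the positions and passage times at the nodes chosen so far;
\item the histories $\omega_1,\omega_2,\dots$ at level $k-1$ of the geodesics through the nodes on level $k$, ordered from left to right;
\item the histories of the geodesics to the given points below level $k$.
\end{itemize}

If $k>1$, apply (\ref{decomp}) in the variables $\omega_a$. The term indexed by $I$ vanishes unless the positions at time $\tau_{k-1}$ of the geodesics $a\in I$ are strictly increasing. These positions also differ from the given points on level $k-1$, and we split the expectation according to how the two sets interlace. This defines level $k-1$ of the diagram. The nodes on level $k$ indexed by $I$ are put in $\cB$, the points at time $\tau_{k-1}$ on their geodesics are put in $\cA$, and the given points on level $k-1$ are tips. We now have a sum of the same kind with $k$ replaced by $k-1$.

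When $k=1$, each term is the expectation of a signed sum of copies of $F$, evaluated at the variables (\ref{XH}) of a diagram and restricted to $\cO$. Theorem \ref{ThMain} completes the proof.
\end{proof}

For two geodesics $\Pi_i=\Pi_{y_i,\tau_2}$ with $y_1<y_2$, (\ref{decomp}) reads
\[
\mathbb{E}F(\Pi_1(\tau_1),\Pi_2(\tau_1))=\mathbb{E}F(\Pi_1(\tau_1),\Pi_1(\tau_1))+\int_{\cO}\big(F(x_1,x_2)-F(x_1,x_1)\big)\ft,
\]
where $\ft$ is the density in (\ref{noncoal}) with $m=2$.

For a second application, let $y_1<\dots<y_m$, and let $C_a$ be the last time at which $\Pi_{y_a,1}$ and $\Pi_{y_{a+1},1}$ agree. The numbers $C_1,\dots,C_{m-1}$ determine the shape of the tree spanned by the $m$ geodesics, together with the times of its branch points. For $s_1,\dots,s_{m-1}\in(0,1)$ we have
\[
\mathbb{P}[C_a<s_a,\ 1\le a<m]=\mathbb{P}[\Pi_{y_a,1}(s_a)\ne\Pi_{y_{a+1},1}(s_a),\ 1\le a<m].
\]
By Theorem \ref{ThAll}, this joint distribution function is a finite signed sum of integrals of (\ref{ftree}).

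\section{Relation to previous formulas}\label{secold}

If the diagram has no edges, there are no $\lambda$-integrals, and (\ref{ftree}) is the joint density of the passage times from the origin to $q$ fixed points. It is then a derivative of the distribution functions in \cite{JoTwo}, \cite{JoRa} and \cite{LiuMulti}. Our use of nested contours on both sides of the critical point is close to that in \cite{LiuMulti} and in the earlier work of Baik and Liu on the periodic TASEP, \cite{BaLi}. For the diagram with two nodes and one edge, (\ref{ftree}) is the density computed in \cite{LiuGeo}, after the change of variables $(h_1,h_2)\mapsto(h_1,h_2-h_1)$. In both cases the formulas agree because they describe the same random variables. We have not tried to transform one into the other directly.

Proposition \ref{PropTransition} allows an arbitrary initial vector, but Lemma \ref{LemFredholm} uses that all geodesics start from one point. The forests that arise from flat or Brownian initial data are therefore not covered here, and neither are families of geodesics with different starting points.

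\end{document}
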